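\documentclass{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}


\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\dist{\operatorname{dist}}

\title{Construction of simply connected manifolds\\ with $2$-negative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\geq 3$, we construct closed simply connected Riemannian manifolds whose curvature operator has at most one nonnegative eigenvalue at each point. This eigenvalue can be made arbitrarily small compared with all the others. In particular, the second intermediate Ricci curvature is negative. Every closed manifold of dimension at least $3$ acquires such a metric after connected sum with a suitable simply connected manifold.
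\end{abstract}

How much negative curvature does it take to make the fundamental group of a closed manifold infinite? By the Cartan--Hadamard theorem, negative sectional curvature is enough. Negative Ricci curvature is not: it exists on every closed manifold of dimension $3$, by Gao and Yau \cite{GY86} (see also \cite{Br89}), and of any higher dimension, by Lohkamp \cite{Lo94}. In K\"ahler geometry, Mohsen \cite{Mo22} answered a question of Yau by constructing compact simply connected manifolds with negative holomorphic bisectional curvature. In his examples the sectional curvature $K$ satisfies
$$
K(v,w)+K(v,Jw)<0
$$
whenever $w$ is orthogonal to $v$ and $Jv$. So a sum of only two sectional curvatures can be negative everywhere on a closed simply connected manifold, at least if the two planes are paired by a complex structure.

We show that in Riemannian geometry no pairing is needed, and that one can come arbitrarily close to the hypothesis of the Cartan--Hadamard theorem.

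Let $\cR$ be the curvature operator on $\bigwedge^2 TM$, normalized by $\langle \cR(v\wedge w),v\wedge w\rangle=K(v,w)$ for orthonormal $v,w$. Let $\lambda_1\geq\lambda_2\geq\cdots$ be its eigenvalues. For $0<\eps\leq 1$, the operator is called {\it $(1+\eps)$-negative} if
$$
\lambda_1+\eps\lambda_2<0 .
$$
In other words, $\lambda_2,\lambda_3,\dots$ are negative and $\lambda_1<\eps|\lambda_2|$. This pointwise condition is invariant under scaling.

\begin{thm}\label{main}
For every $n\geq 3$ and every $0<\eps\leq 1$, there exists a closed simply connected Riemannian manifold of dimension $n$ whose curvature operator is everywhere $(1+\eps)$-negative.
\end{thm}

The range of $\eps$ is sharp, since for $\eps=0$ the condition implies $K<0$. For $n=3$ and $\eps=1$ the condition means negative Ricci curvature, and the statement is due to Gao and Yau. With the opposite sign the picture is entirely different: B\"ohm and Wilking \cite{BW08} proved that a closed manifold with $2$-positive curvature operator is diffeomorphic to a spherical space form.

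Theorem \ref{main} leads to a stable version of Lohkamp's existence theorem, for this much stronger curvature condition.

\begin{thm}\label{stable}
Let $M$ be a closed connected manifold of dimension $n\geq 3$ and let $0<\eps\leq 1$. There exists a closed simply connected manifold $\Sigma$, bounding a parallelizable manifold, such that $M\#\Sigma$ carries a metric with $(1+\eps)$-negative curvature operator.
\end{thm}

Recall that $\mathrm{Ric}_k<0$ means $\sum_{i=1}^kK(v,w_i)<0$ for all orthonormal $v,w_1,\dots,w_k$. This condition gets weaker as $k$ goes from $1$ (negative sectional curvature) to $n-1$ (negative Ricci curvature). We have $K(v,w_1)+K(v,w_2)\leq\lambda_1+\lambda_2$, and $M\#\Sigma$ has the same fundamental group as $M$. Hence:

\begin{cor}\label{groups}
For every $n\geq 4$, every finitely presented group is the fundamental group of a closed Riemannian $n$-manifold with $\mathrm{Ric}_2<0$.
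\end{cor}

Thus $k=1$ is the only value for which $\mathrm{Ric}_k<0$ restricts the fundamental group. In dimension $n\geq5$, we know of no earlier closed manifold with finite fundamental group and $\mathrm{Ric}_2<0$.

\medskip

Remark. We make no claim about K\"ahler metrics, and the proof does not use the Donaldson--Auroux theory on which \cite{Mo22} rests. Our method does not remove the summand $\Sigma$ in general. For instance, it does not decide whether $S^n$ has a metric with $\mathrm{Ric}_2<0$ for $n\geq 5$.

\medskip

The idea is to kill the fundamental group of a closed hyperbolic manifold by surgery. To control the curvature we need very thick tubes around the surgery curves. Killing closed geodesics with thick tubes is a small cancellation quotient, which one expects to be infinite. We use curves that are almost horocycles instead. The main tool, Theorem \ref{thick}, says that such curves can have arbitrarily thick disjoint tubes and still normally generate the fundamental group.

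Section \ref{tools} states this tool and collects preliminaries. In Section \ref{handles} we attach handles to a manifold while keeping the curvature condition. Theorems \ref{main} and \ref{stable} are proved in Section \ref{proofs}, by induction on the dimension. Section \ref{theory} contains the proof of Theorem \ref{thick}, and is independent of Sections \ref{handles} and \ref{proofs}.

\section{Surgery along horocycles}\label{tools}

\subsection{Admissible metrics}

Fix $0<\eps\leq1$. We call a symmetric operator {\it admissible} if it is $(1+\eps)$-negative, and a metric {\it admissible} if its curvature operator is admissible at every point. The function
$$
\lambda_1+\eps\lambda_2=(1-\eps)\lambda_1+\eps(\lambda_1+\lambda_2)
$$
is convex and monotone on symmetric operators. So admissible operators form an open convex cone which contains the negative definite ones, and an operator bounded above by an admissible one is admissible.

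\begin{lem}\label{warp}
Let $(B,g_B)$ be a Riemannian manifold. If $\dim B\geq2$, assume $\lambda_1<\eps$. If $\dim B\geq3$, assume also that $g_B$ is admissible. Let $m\geq1$ with $\dim B+m\geq3$, and let $r$ be the distance to a point of $\HH^m$. Then the metric
\begin{equation}\label{model}
\cosh^2 r\; g_B+g_{\HH^m}
\end{equation}
on $B\times\HH^m$ is admissible.
\end{lem}

\begin{proof}
The Hessian of $\cosh r$ is $\cosh r\; g_{\HH^m}$. By the warped product formulas, the curvature operator is $(\cR_B-\sinh^2r\,\Id)/\cosh^2r$ on $\bigwedge^2TB$, and $-\Id$ on the orthogonal complement. This is a convex combination of $\cR_B\oplus(-\Id)$ and $-\Id$, which are both admissible.
\end{proof}

A {\it hyperbolic ball of radius $\rho$} in an $n$-manifold is an open subset isometric to the ball of radius $\rho$ in $\HH^n$. The induction will run on the following objects.

\begin{defn}
For $j\geq3$, a {\it $\rho$-core} of dimension $j$ is a closed simply connected $j$-manifold which bounds a parallelizable manifold, equipped with an admissible metric containing a hyperbolic ball of radius $\rho$. For $j=3$ we require the manifold to be $S^3$. For $j=1,2$, the term simply means the sphere $S^j$.
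\end{defn}

If $F$ is a core, $F_0$ denotes the complement of an open ball in $F$.

\subsection{Horocyclic tubes}

Write the hyperbolic metric as
$$
g_{\rm hyp}=\frac{dx^2+|dz|^2+dy^2}{y^2},\qquad x\in\R,\quad z\in\R^{n-2},\quad y>0 .
$$
Let $B(R)$ be the closed ball of radius $R$ centered at $(z,y)=(0,1)$ in the hyperbolic hyperplane $\{x=0\}$. For an integer $L\geq1$, set
$$
T_L(R)=(\R/L\Z)\times B(R),
$$
with the metric $g_{\rm hyp}$. The {\it axis} $\{z=0,\ y=1\}$ of this tube is a closed horocycle.

By a {\it framing} we always mean a stable trivialization of the tangent bundle. Up to homotopy, $S^1\times D^{n-1}$ has two framings compatible with its orientation. The one that comes from $D^2\times D^{n-1}$ is the {\it bounding} framing.

\begin{thm}\label{thick}
Let $n\geq4$, $R>0$ and $\delta>0$. There exist a closed connected framed hyperbolic $n$-manifold $N$ and finitely many embeddings $\Phi_i:T_{L_i}(R)\to N$, with disjoint images, such that:
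\begin{enumerate}
\item the metric $\Phi_i^*g_N$ is $\delta$-close to $g_{\rm hyp}$ in the $C^2$ norm;
\item the framing of $N$ pulls back under $\Phi_i$ to the bounding framing;
\item the images of the axes normally generate $\pi_1(N)$.
\end{enumerate}
\end{thm}

\subsection{Cobordisms}

We use two classical results. Cobordisms are compact. Their ends may have boundary, in which case the cobordism and its handle decompositions are products along the sides.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} {\it Surgery below the middle dimension} \cite[Theorem 1.2]{Wa70}. A map from a compact framed $n$-manifold to a finite complex can be made $\lfloor n/2\rfloor$-connected by framed surgeries in the interior. It is then bijective on $\pi_i$ for $i\leq\lfloor n/2\rfloor-1$.

\item\label{T2} {\it Geometrical connectivity} \cite{Wa71}. Let $E$ be an $n$-dimensional cobordism from $\partial_-E$ to $\partial_+E$. If the pair $(E,\partial_+E)$ is $r$-connected and $r\leq n-4$, then $E$ can be built on $\partial_+E$ without handles of index $\leq r$. Dually, it can be built on $\partial_-E$ with handles of index $\leq n-r-1$.
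\end{enumerate}

\section{Attaching handles at infinity}\label{handles}

\subsection{Conformally compact metrics}

Let $X$ be a manifold with boundary, of dimension $n\geq3$, not necessarily compact or connected. Let $y\geq0$ be a defining function of $\partial X$. A metric $g$ on the interior is {\it conformally compact} if $\bar g=y^2g$ extends to a smooth metric on $X$. We say that $g$ is {\it good} if it is conformally compact and admissible. For example, the Poincar\'e ball model shows that the metric of Lemma \ref{warp} is good on $B\times D^m$.

The germ of a good metric along the boundary can be changed at will. This is the familiar device of deforming a metric slowly at a large radius, as in \cite{GT87,FJ89,On20}.

\begin{lem}\label{germ}
Let $g$ be a good metric on $X$. Let $g'$ be a conformally compact metric which equals $g$ outside a compact set $A\subset X$. For every small $\delta>0$, there is a good metric which equals $g'$ near $\partial X$ and equals $g$ outside $A\cap\{y<\delta\}$.
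\end{lem}

\begin{proof}
Choose $\chi:[0,\infty)\to[0,1]$ equal to $1$ near $0$, supported in $[0,\delta)$, and such that $y|\chi'|+y^2|\chi''|\leq\delta$. A slowly varying function of $\log y$ will do. Put $\bar h=\bar g+\chi(y)(\bar g'-\bar g)$. By the formula for a conformal change, the curvature operator of $y^{-2}\bar h$ is
$$
-|dy|^2_{\bar h}\,\Id+O\left(y\,|\nabla^2y|_{\bar h}+y^2\,|\cR_{\bar h}|\right).
$$
On $A\cap\{y<\delta\}$ the function $|dy|_{\bar h}$ has a positive lower bound independent of $\delta$. Moreover $\nabla^2y=O(1+|\chi'|)$ and $\cR_{\bar h}=O(1+|\chi'|^2+|\chi''|)$. So the error term is $O(\delta)$, and the operator is negative definite there.
\end{proof}

We now attach handles in which the central disk is replaced by a punctured core.

\begin{lem}\label{corehandle}
Let $g$ be a good metric on $X$, and let $S^{j-1}\times D^{n-j}$ be embedded in $\partial X$, where $1\leq j\leq n-1$. Fix a compact neighborhood of this set in $X$. There exists $\rho$ such that, for every $\rho$-core $F$ of dimension $j$, the manifold
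$$
X\cup_{S^{j-1}\times D^{n-j}}\left(F_0\times D^{n-j}\right)
$$
has a good metric which equals $g$ on the part of $X$ outside that neighborhood.
\end{lem}

\begin{proof}
Let $m=n-j$, let $z$ be the coordinate on $D^m$, and let $g_S$ be the unit round metric of $S^{j-1}$. Use $y$ as a collar coordinate and put $s=(y^2+|z|^2)^{1/2}$. By Lemma \ref{germ} we may assume, for some small $s_0>0$, that
$$
g=\frac{g_S+|dz|^2+dy^2}{y^2}\qquad\text{on }\{s\leq 2s_0\}.
$$
Introduce Fermi coordinates around the geodesic $\{z=0\}$ of the half-space $\{(z,y)\}$. That is, put $t=-\log s$ and $\cosh r=s/y$, and identify each hemisphere $\{s=\text{const}\}$ with $\HH^m$. Then
$$
g=\cosh^2r\,\left(dt^2+e^{2t}g_S\right)+g_{\HH^m}.
$$
So the region $\{s\leq s_0\}$ has the form (\ref{model}), where $B$ is the funnel $[t_0,\infty)\times S^{j-1}$ with $t_0=-\log s_0>0$.

We claim that $F_0$ has a metric which agrees with that of the funnel near $t=t_0$ and satisfies the hypotheses of Lemma \ref{warp}. The lemma follows by replacing the region $\{s\leq s_0\}$ with $F_0\times D^m$, carrying the metric (\ref{model}).

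For $j=1$, take an interval. For $j\geq2$, we continue the funnel by a metric $dt^2+f(t)^2g_S$, with $f=e^t$ near $t_0$. The eigenvalues of its curvature operator are $-f''/f$ and, if $j\geq3$, $(1-f'^2)/f^2$.

For $j=2$, let $f$ follow a solution of $f''=-\eps f/2$ until its slope is less than $-1$. This happens before $f$ vanishes, because $f'(t_0)>1$. Then bend $f$ convexly until the slope is $-1$, and continue linearly to zero. Smoothing with $f''\geq-\eps f/2$ gives a disk of curvature $<\eps$.

For $j\geq3$, choose $\rho$ with $\sinh(\rho-1)>e^{t_0}$. Given a $\rho$-core $F$, remove the concentric ball of radius $\rho-1$ from its hyperbolic ball. Multiply lengths by a factor $b\geq1$ so large that $\lambda_1<\eps$. Near its boundary, the resulting metric on $F_0$ has the form $dt^2+f^2g_S$. On the boundary, $f=b\sinh(\rho-1)$ and the inward derivative is $f'=\cosh(\rho-1)$. Both numbers exceed $e^{t_0}$. So we can join the two germs of $f$, over an interval of suitable length, by a function with $f''>0$. On this interval $f'>1$, and the curvature operator is negative definite.
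\end{proof}

\subsection{Ordinary handles}

In the rest of this section we make the following induction hypothesis.

\medskip
\noindent $(H_n)$ {\it For every $j<n$ and every $\rho$, there is a $\rho$-core of dimension $j$.}

\begin{prop}\label{low}
Assume $(H_n)$. Let $X$ have a good metric, and let $X'$ be obtained from $X$ by attaching a handle of index $j\leq n-1$. If $j\leq\max(3,\lceil n/2\rceil)$, then $X'$ has a good metric. It can be chosen equal to the given one outside any compact neighborhood of the handle.
\end{prop}

\begin{proof}
For $j=0$, add a copy of $\HH^n$. For $1\leq j\leq3$ the cores are spheres, so Lemma \ref{corehandle} applies directly. We continue by induction on $j$. Suppose $j\geq4$ and $n\geq2j-1$, and let $F$ be a core to which Lemma \ref{corehandle} applies.

First, $F$ embeds in $S^n$ with trivial normal bundle. Indeed, $F$ bounds a connected parallelizable manifold $Z$, which we may take simply connected by \ref{T1}. By \ref{T2} with $r=1$, $Z$ is built from handles of index $\leq j-1$. By Hirsch's theorem \cite{Hi59}, $Z$ immerses in $\R^n$ with trivial normal bundle. Since $2(j-1)<n$, a generic such immersion is injective on a spine of $Z$. It is then injective on a neighborhood of the spine, which contains a copy of $Z$.

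Remove from $S^n$ a small ball centered on $F$. We obtain an embedding
$$
F_0\times D^{n-j}\subset D^j\times D^{n-j}
$$
which is the identity on $S^{j-1}\times D^{n-j}$. The closure $E$ of its complement is a cobordism from $\partial_-E=F_0\times S^{n-j-1}$ to $\partial_+E=D^j\times S^{n-j-1}$. Both $E$ and $\partial_+E$ are simply connected, since $n-j\geq3$. By duality and excision,
$$
H_i(E,\partial_+E)\cong H^{n-i}(E,\partial_-E)\cong\widetilde H^{\,n-i-1}(F_0).
$$
This group vanishes for $i\leq n-j$, because $H^{j-1}(F_0)\cong H_1(F)=0$ and $F_0$ has no cohomology in higher degrees. So $(E,\partial_+E)$ is $(n-j)$-connected. As $n-j\leq n-4$, \ref{T2} shows that $E$ is built on $\partial_-E$ with handles of index $\leq j-1$.

Now attach $F_0\times D^{n-j}$ to $X$ by Lemma \ref{corehandle}, and then attach the handles of $E$ by induction. The result is $X'$.
\end{proof}

Handles of higher index require an auxiliary manifold. Let $n\geq5$, let $F$ be a core of dimension $j$ with $3\leq j\leq n-1$, and put $a=n-j-1$. Write $F=\partial Z$ with $Z$ connected and parallelizable, and frame $Z\times S^a$ as a part of the boundary of $Z\times D^{a+1}$. Apply \ref{T1} to the projection $Z\times S^a\to S^a$ (on each component if $a=0$). We get a framed manifold $U$ and a map $\theta$,
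\begin{equation}\label{U}
\partial U=F\times S^a,\qquad \theta:U\to S^a,
\end{equation}
where $\theta$ is the projection on a collar of $\partial U$ and is bijective on $\pi_i$ for $i\leq\lfloor n/2\rfloor-1$. Note that $1\leq\lfloor n/2\rfloor-1\leq n-4$.

\begin{prop}\label{high}
Assume $(H_n)$. Let $X$ be a compact connected $n$-manifold with nonempty boundary. There is a closed simply connected manifold $\Sigma$, bounding a parallelizable manifold, such that the interior connected sum $X\#\Sigma$ has a good metric.
\end{prop}

\begin{proof}
Build $X$ from a ball by attaching handles of index $\leq n-1$. Interior connected sums do not change the boundary, so it is enough to treat one handle, of index $j$, up to such a sum. By Proposition \ref{low} we may assume $j\geq4$, so that $n\geq5$.

Attach $F_0\times D^{a+1}$ by Lemma \ref{corehandle}. Regard the manifold $U$ of (\ref{U}) as a cobordism from $F_0\times S^a$ to $D^j\times S^a$. The restriction of $\theta$ to the latter is a homotopy equivalence, so $(U,D^j\times S^a)$ is $(\lfloor n/2\rfloor-1)$-connected. By \ref{T2}, $U$ is built on $F_0\times S^a$ with handles of index $\leq\lceil n/2\rceil$. Attach them by Proposition \ref{low}.

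Altogether we have attached the complement of the ball $D^j\times D^{a+1}$ in the closed manifold
$$
\Sigma=(F\times D^{a+1})\cup U .
$$
This amounts to attaching the original handle and taking the connected sum with $\Sigma$. The manifold $\Sigma$ is simply connected by van Kampen's theorem; when $a=1$, the generator of $\pi_1(U)$ bounds a disk in $F\times D^2$. It is obtained from $\partial(Z\times D^{a+1})$ by framed surgeries, so it bounds a parallelizable manifold.
\end{proof}

\subsection{Killing a closed horocycle}

\begin{prop}\label{plug}
Let $n\geq4$ and assume $(H_n)$. There exists $R_0>1$ with the following property. For every integer $L\geq1$ there is a compact simply connected manifold $V_L$, with $\partial V_L=\partial T_L(1)$, such that:
\begin{enumerate}
\item the restriction to $\partial V_L$ of the bounding framing of $T_L(1)$ extends over $V_L$;
\item the manifold obtained from $T_L(R_0)$ by replacing $T_L(1)$ with $V_L$ has an admissible metric which equals $g_{\rm hyp}$ near $\partial T_L(R_0)$.
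\end{enumerate}
\end{prop}

The point is that $R_0$ does not depend on $L$.

\begin{proof}
Step 1. We construct a manifold $V$ with boundary $S^{n-2}\times S^1$ and a good metric. Let $F$ be a core of dimension $n-2$, scaled so that $\lambda_1<\eps$ (a large round sphere if $n=4$). Lemma \ref{warp} gives a good metric on $F\times D^2$. If $n=4$, put $V=F\times D^2$.

If $n\geq5$, take $U$ as in (\ref{U}), with $a=1$. Remove from a collar of $\partial U$ the interior of a product tube $D^{n-1}\times S^1$. We get a cobordism $U'$ from $F\times S^1$ to $S^{n-2}\times S^1$. This does not change $\pi_i$ for $i\leq n-3$, so $(U',S^{n-2}\times S^1)$ is $(\lfloor n/2\rfloor-1)$-connected. By \ref{T2} and Proposition \ref{low}, the manifold $V=(F\times D^2)\cup U'$ has a good metric.

In both cases the metric is given by (\ref{model}) near $F=F\times\{0\}$. There is a map $\theta:V\setminus F\to S^1$ which is an isomorphism on $\pi_1$, equals the angular coordinate near $F$, and equals the projection on $\partial V$.

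\medskip

Step 2. The metric $g_{\rm hyp}$ is good on $X_0=(\R/\Z)\times\R^{n-2}\times[0,\infty)$. Join $X_0$ to $V$ by a copy of $S^1\times D^{n-2}\times[0,1]$, attached along product regions $S^1\times D^{n-2}$ in the two boundaries. This is the attachment of a $1$-handle and a $2$-handle. So the resulting manifold $X_1$ has a good metric, equal to $g_{\rm hyp}$ outside a compact set and unchanged near $F$.

Joining $S^1\times D^{n-1}$ to $X_0$ in the same way would give $X_0$ back. Hence $X_1$ is diffeomorphic to $X_0$ with $T_1(1)$ replaced by $V$, by a diffeomorphism which is the identity near $F$ and outside a compact set. Make this identification, and use Lemma \ref{germ} to make the metric equal to $g_{\rm hyp}$ near $\{y=0\}$. It now differs from $g_{\rm hyp}$ only on a compact subset of the interior. This defines $R_0$ and proves assertion 2 for $L=1$.

\medskip

Step 3. The maps $x$ and $\theta$ together define a map $X_1\setminus F\to\R/\Z$. Take the associated $L$-fold cyclic cover, branched along $F$, and let $V_L$ be the preimage of $V$. The group $\pi_1(V_L\setminus F)\cong\Z$ is generated by a meridian of $F$, so $V_L$ is simply connected. The pulled-back metric is as required, except along $F$. For $r\leq r_0$, say, it reads
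$$
\cosh^2r\;g_F+dr^2+f(r)^2d\vartheta^2,\qquad \vartheta\in\R/2\pi L\Z,\quad f(r)=\sinh r .
$$
For $L\geq2$ we remove the cone singularity by changing $f$, as in \cite{GT87}. Let $\delta>0$ be small. On $[r_0/2,r_0]$, interpolate from $\sinh(r-\delta)$ to $\sinh r$. This $C^2$-small change keeps the metric admissible. On $[0,r_0/2]$, take
$$
f(r)=\max\left(L^{-1}\sinh r,\ \sinh(r-\delta)\right),
$$
with the corner rounded so that $f''\geq f$. The metric is then smooth along $F$. On this interval $f'\sinh r-f\cosh r$ is nondecreasing and vanishes at $0$, so $f'/f\geq\coth r$. The only entries of the curvature operator that depend on $f$ are the eigenvalues $-f''/f$ and $-(f'/f)\tanh r$. They were equal to $-1$ and are now at most $-1$. So the metric is admissible.

It remains to check assertion 1. For $n=4$ it is clear, since $V_L=S^2\times D^2$. For $n\geq5$, pull back the framing of $U$ to its cyclic cover. On a collar of the boundary, which contains the removed tube, it is the product of the framing of $Z$ with some framing of the circle. Twist it by the composite of the lift of $\theta$ with a suitable loop in $SO$, so that the circle gets the framing induced by $D^2$. The result extends over $F\times D^2$ and is the bounding framing on the tube.
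\end{proof}

\section{Proof of Theorems \ref{main} and \ref{stable}}\label{proofs}

We prove by induction on $n\geq3$ that $\rho$-cores of dimension $n$ exist for every $\rho$. This contains Theorem \ref{main}.

\subsection{Dimension three}

We use a variant of the filling construction of Gao and Yau \cite{GY86}. By a theorem of Purcell and Souto \cite[Corollary 1.2]{PS10}, there is a hyperbolic knot complement in $S^3$ which contains a hyperbolic ball of radius $\rho$. Its cusp is the quotient of
$$
dt^2+e^{2t}(d\vartheta^2+dz^2),\qquad t\leq t_0,\quad\vartheta\in\R/2\pi\Z,\quad z\in\R,
$$
by a translation in $(\vartheta,z)$, where the $\vartheta$-circles are meridians of the knot.

On $\R^2\times\R$, consider the metric $dr^2+f(r)^2d\vartheta^2+h(r)^2dz^2$, where
$$
h(r)=1+r^2,\qquad f(r)=\int_0^r(1+u^2)^{-\eps/2}\,du .
$$
Put $\kappa=f'h'/(fh)$. Since $f$ is concave, $f'/f\leq1/r$, and so $0<\kappa\leq2/h$. The eigenvalues of the curvature operator are
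$$
-\frac{f''}{f}=\frac{\eps\kappa}{2},\qquad -\kappa,\qquad -\frac{h''}{h}=-\frac2h .
$$
Hence this metric is admissible.

Take $r_1$ large and $b=3/r_1$. For $r\geq r_1$, replace $f$ and $h$ by $f(r_1)e^{b(r-r_1)}$ and $h(r_1)e^{b(r-r_1)}$. Both derivatives jump upwards at $r_1$. Round the corners over a very short interval. There the three eigenvalues exceed their left limits at $r_1$ by an arbitrarily small amount at most, so the metric stays admissible.

After multiplying lengths by $b$, the outer part is a hyperbolic cusp metric. It starts with meridians of length about $6\pi f(r_1)/r_1$, which tends to $0$ as $r_1\to\infty$. The whole metric is invariant under translations in $(\vartheta,z)$. So, after rescaling $z$, it descends to a solid torus which can be glued in as deep in the cusp as we wish. This gives the required metric on $S^3$.

\subsection{The induction step}

Let $n\geq4$ and assume $(H_n)$. We first show that, for every $\rho'$, there is a closed simply connected framed $n$-manifold $M_0$ with an admissible metric containing two disjoint hyperbolic balls of radius $\rho'$.

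Let $R_0$ be given by Proposition \ref{plug}. Choose $R$ so large that, for every $L\geq 1$, the region $T_L(R-1)\setminus T_L(R_0)$ contains two disjoint hyperbolic balls of radius $\rho'$. One can center them at $z=0$, $y=e^{-R/2}$ and $x=0,\frac12$.

Apply Theorem \ref{thick} with this $R$ and a small $\delta$. Using a fixed cut-off function on $B(R)$, change the metric of $N$ inside each tube so that it equals $g_{\rm hyp}$ on $T_{L_i}(R-1)$. If $\delta$ is small enough, the curvature operator remains negative definite.

Now replace each $T_{L_i}(1)$ by $V_{L_i}$. By Proposition \ref{plug}, the resulting closed manifold $M_0$ has a framing and an admissible metric containing the two balls. Removing the tubes does not change $\pi_1(N)$, since the axes have codimension at least $3$. The axes normally generate this group and the $V_{L_i}$ are simply connected. So $M_0$ is simply connected.

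It remains to obtain a framed boundary. Let $p$ be the order of the framed bordism group in dimension $n$, which is finite by Serre's theorem. Let $X$ be the complement of $p$ disjoint balls in $S^n$. By Proposition \ref{high}, some $X\#\Sigma$ has a good metric. By Lemma \ref{germ}, we may assume that each of its $p$ ends is isometric to the exterior of a ball of radius $\rho_0$ in $\HH^n$.

Construct $M_0$ with $\rho'>\max(\rho,\rho_0+1)$. Cut each end at radius $\rho_0+1$, and glue in a copy of $M_0$ from which a hyperbolic ball of that radius has been removed, using the same orientation each time. We get an admissible metric on the connected sum of $\Sigma$ and $p$ copies of $M_0$. This manifold is simply connected and framed null-bordant, and it still contains a hyperbolic ball of radius $\rho$. It is a $\rho$-core, and Theorem \ref{main} is proved.

\subsection{Arbitrary manifolds}

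We now know that $(H_n)$ holds for all $n$. Let $M$ be as in Theorem \ref{stable}, and let $X$ be the complement of a ball in $M$. By Proposition \ref{high} and Lemma \ref{germ}, some $X\#\Sigma_1$ has an admissible metric whose end is isometric to the exterior of a ball of radius $\rho_0$ in $\HH^n$. Close this end as above, with a $(\rho_0+2)$-core $F$ of dimension $n$. We obtain an admissible metric on $M\#\Sigma_1\#F$. This proves Theorem \ref{stable}, with $\Sigma=\Sigma_1\#F$.

\section{Proof of Theorem \ref{thick}}\label{theory}

The manifold $N$ will be a finite cover of a fixed arithmetic manifold. We first carry $\pi_1(N)$ by a graph which, in any large ball, lies near only a few totally geodesic subspaces of dimension $3$. We then push the cycles of this graph along the geodesic flow for a long time $\Lambda$, in random directions. They become almost horocyclic. Their length is multiplied by $e^\Lambda$, while the room available to them is multiplied by $e^{(n-1)\Lambda}$. For $n\geq4$ this is enough to keep them far apart.

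Throughout this section $\Lambda$ is large. The letter $C$ and the symbol $O$ refer to constants independent of $\Lambda$, which may depend on $n$ and $R$.

\subsection{Fibered subgroups}

Realize $\HH^n$ by means of the quadratic form $-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$, and let $G$ be its group of orientation-preserving isometries. The matrices of $G$ with entries in $\Z[\sqrt2]$ form a cocompact lattice. Sullivan \cite{Su79} showed that every closed hyperbolic manifold has a stably parallelizable finite cover. So we can fix a torsion-free subgroup $\Gamma_0$ of finite index in this lattice, and a framing of $\Gamma_0\backslash\HH^n$. We need two further theorems.
\begin{itemize}
\item Every closed hyperbolic $3$-manifold has a finite cover which fibers over the circle (Agol \cite{Ag13}).
\item If a subgroup $H\subset\Gamma_0$ acts cocompactly on a totally geodesic subspace of $\HH^n$, then some finite index subgroup of $H$ is a retract of a finite index subgroup of $\Gamma_0$ (Bergeron, Haglund and Wise \cite{BHW11}, using \cite{Ha08}).
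\end{itemize}

Let $W\subset\R^{n+1}$ be an indefinite subspace defined over $\Q(\sqrt2)$. The elements of $\Gamma_0$ which act trivially on $W^\perp$ form a group $\Gamma_0(W)$, acting cocompactly on $W\cap\HH^n$.

Let $W_0$ be the $(x_0,x_1)$-plane, and let $\cS\subset\Gamma_0\setminus\{1\}$ be a finite generating set. For each $s\in\cS$, choose a $4$-dimensional subspace $W_s\supset W_0+sW_0$ defined over $\Q(\sqrt2)$. Put $P_s=W_s\cap\HH^n$, a copy of $\HH^3$. The two theorems give:
\begin{itemize}
\item a finite index subgroup $H_s\subset\Gamma_0(W_s)$ which is a retract of a finite index subgroup $\Gamma_s\subset\Gamma_0$;
\item a surjection $\phi_s:H_s\to\Z$ whose kernel $K_s$ is a surface group.
\end{itemize}
Extend $\phi_s$ to $\Gamma_s$ by the retraction. Fix $t_s\in H_s$ with $\phi_s(t_s)=1$, a finite set of nontrivial generators of $K_s$, and one of these generators $k_s$.

The stabilizer of $P_s$ in $\Gamma_s$ is exactly $H_s$. Indeed, it contains $H_s$ with finite index and retracts onto it. The kernel of this retraction is finite, hence trivial.

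Finally, $\Gamma_0(W_s)$ contains both $\Gamma_0(W_0)$ and $s\Gamma_0(W_0)s^{-1}$. So we can fix an element $b\neq1$ of $\Gamma_0(W_0)$ such that
\begin{equation}\label{chain}
b\in H_s\quad\text{and}\quad sbs^{-1}\in H_s\qquad\text{for every }s\in\cS .
\end{equation}

\subsection{The covering}

Fix a point $o\in\HH^n$. A {\it ball} of $\Gamma_0$ will mean a set $\{g:\ \dist(go,g_0o)\leq2\Lambda\}$ with $g_0\in\Gamma_0$. It has at most $Ce^{2(n-1)\Lambda}$ elements. Put $m=\lceil e^{2n\Lambda}\rceil$.

\begin{lem}\label{cover}
There is a normal subgroup $\Gamma\subset\Gamma_0$ of index at most $e^{C\Lambda}$ such that, for every $s\in\cS$:
\begin{enumerate}[label=(\alph*)]
\item\label{inj} every nontrivial element of $\Gamma$ moves every point of $\HH^n$ by more than $5\Lambda$;
\item\label{sep} a ball meets at most one coset from each $\Gamma$-orbit of cosets $gH_s$;
\item\label{ord} $\phi_s(\Gamma\cap H_s)\subset m\Z$, and $b$ and $k_s$ have order at least $m^3$ in $\Gamma_0/\Gamma$.
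\end{enumerate}
\end{lem}

\begin{proof}
Apply the retraction theorem to the cyclic groups generated by $b$ and by the $k_s$. For each of these elements, we get a homomorphism from a finite index subgroup of $\Gamma_0$ to $\Z$ which is nonzero on a power of that element. Reduce these homomorphisms and the $\phi_s:\Gamma_s\to\Z$ modulo $m^4$. Let $\Gamma$ be the intersection of all conjugates of their kernels with the congruence subgroup of level $m$. Each kernel has a bounded number of conjugates, so the index is at most $m^C$. Assertion \ref{ord} follows, since the orders are at least $m^4/C$.

If $\gamma\in\Gamma_0$ moves $o$ by at most $5\Lambda+C$, its entries are $O(e^{5\Lambda})$. Their Galois conjugates are $O(1)$, because the conjugate quadratic form is definite. An element of $m\Z[\sqrt2]$ satisfying these two bounds has norm less than $m^2$ in absolute value, so it is zero. Apply this to the entries of $\gamma-1$. Since $\Gamma$ is normal and $\Gamma_0$ is cocompact, we get \ref{inj}.

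By normality, it is enough to prove \ref{sep} for two cosets $H_s$ and $\gamma H_s$, with $\gamma\in\Gamma$. If they meet the same ball, some element $\eta=h^{-1}\gamma h'$, with $h,h'\in H_s$, moves $o$ by at most $4\Lambda$. Let $\sigma$ be a fixed nonzero multiple of the orthogonal projection onto $W_s$, with entries in $\Z[\sqrt2]$. It commutes with $H_s$, so $\eta\sigma-\sigma\eta\equiv0$ modulo $m$. As above, $\eta\sigma=\sigma\eta$. So $\eta$ and $\gamma$ preserve $P_s$. Since $\gamma\in\Gamma_s$, we conclude that $\gamma\in H_s$.
\end{proof}

We set $N=\Gamma\backslash\HH^n$, with the pulled-back framing.

\subsection{A sparse connected graph}

We consider graphs with vertices in $\Gamma_0$ and labelled edges of two kinds. An {\it $s$-edge} joins $g$ to $gh$, where $h$ is $t_s$ or one of the chosen generators of $K_s$. The $s$-edges within one coset $gH_s$ form a {\it sheet}. A {\it bridge} joins $g$ to $gs^{-1}$, with $s\in\cS$, and counts as a sheet by itself. The group $\Gamma_0$ acts by left multiplication.

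The next proof adapts an argument from the theory of cost \cite{Ga00}: subgroups which are cheap to connect, and which meet in infinite subgroups, generate a group which is cheap to connect. See \cite{AGN17} for related constructions in finite covers. Here we need sparsity in every ball, and not only on average.

\begin{lem}\label{sparse}
There is a nonempty connected $\Gamma$-invariant graph $Y$ such that, for every ball, the edges of $Y$ with a vertex in that ball belong to at most $C\Lambda^2$ sheets.
\end{lem}

\begin{proof}
We make two kinds of random choices, all independent.

For each $s$ and each $\Gamma$-orbit of cosets, fix $g$ such that $gH_s$ is in the orbit, and pick $\tau\in\Z/m\Z$ uniformly. The sets $\gamma g\,\phi_s^{-1}(i)$, with $\gamma\in\Gamma$ and $i\equiv\tau$, are called {\it levels}. Each level is a coset of $K_s$. By Lemma \ref{cover}\ref{ord}, the levels in $gH_s$ are exactly the sets $g\,\phi_s^{-1}(i)$ with $i\equiv\tau$. We put into $Y$ all $s$-edges which join two points of the same level.

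Next, {\it mark} each $\Gamma$-orbit in $\Gamma_0$ with probability $m^{-2}$. For every marked element $x$ and every $s$, we put into $Y$ the bridge from $x$ to $xs^{-1}$, and the two paths of $s$-edges
$$
(xt_s^i)_{|i|\leq m}\qquad\text{and}\qquad(xs^{-1}t_s^i)_{|i|\leq m}.
$$

{\it Connectedness.} Each coset of $\langle b\rangle$ or of $\langle k_s\rangle$ meets at least $m^3$ orbits of $\Gamma$. So it contains a marked element, except with probability at most $e^{-m}$. There are at most $e^{C\Lambda}$ such cosets modulo $\Gamma$. With probability tending to $1$, they all contain marked elements. Assume that this is so.

Each level is connected in $Y$. It contains a marked element, whose path reaches the two adjacent levels. Each of the paths above meets a level. Hence the $s$-edges of $Y$ in any coset $gH_s$ form a connected graph. By (\ref{chain}), this graph contains the marked elements of $g\langle b\rangle$. It also contains $xs^{-1}$ for every marked $x\in gs\langle b\rangle$. Thanks to the bridges, the marked elements of $g\langle b\rangle$ and of $gs\langle b\rangle$ all lie in one component of $Y$. This holds for all $g$ and $s$, and $\cS$ generates $\Gamma_0$. So $Y$ is connected.

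{\it Sparsity.} Fix a ball $\cB$. For each $s$ and each orbit of cosets of $H_s$, consider the event that one of its levels meets $\cB$. The probabilities of these events add up to at most $C|\cB|/m$. There are at most $Cm|\cB|$ orbits in $\Gamma_0$ whose bridges or paths would meet $\cB$ if the orbit were marked. For each of them, consider the event that it is marked.

All these events are independent, and their probabilities add up to at most $C|\cB|/m\leq1$. By Lemma \ref{cover}\ref{inj} and \ref{sep}, each event accounts for at most $C$ sheets at $\cB$. The probability that $k=\lceil\Lambda^2\rceil$ or more of them occur is at most $1/k!$. There are at most $e^{C\Lambda}$ balls modulo $\Gamma$. So, with probability tending to $1$, the required bound holds for every ball.
\end{proof}

Since $Y$ is connected, $\pi_1(\Gamma\backslash Y)$ surjects onto $\Gamma$. To choose cycles in $\Gamma\backslash Y$ we use the decongestion lemma of Freedman and Hastings \cite{FH21}. We include the argument, because we need the conclusion for the fundamental group.

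\begin{lem}\label{cycles}
The fundamental group of a finite connected graph with at most $e^{C\Lambda}$ edges is normally generated by a family of simple cycles in which each edge is used $O(\Lambda^2)$ times.
\end{lem}

\begin{proof}
Repeat the following operation until no cycle is left. Remove hanging trees, and regard each maximal path through vertices of degree $2$ as a single edge. What remains is a circle or a graph of minimal degree at least $3$. In both cases there is a simple cycle made of at most $\ell=O(\Lambda)$ such paths. Record this cycle, and delete one of its paths, chosen uniformly at random.

The graph stays connected, and the deleted path belongs to no later cycle. So attaching disks along the recorded cycles gives a complex which collapses to a tree. Each time an edge is used, it is deleted with probability at least $1/\ell$. So it is used more than $k$ times with probability at most $e^{-k/\ell}$. A union bound over the edges, with $k$ a large multiple of $\Lambda^2$, finishes the proof.
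\end{proof}

From now on we fix such a family of oriented cycles in $\Gamma\backslash Y$.

\subsection{Random curves}

Use the half-space model $\R^{n-1}\times(0,\infty)$ with $o=(0,1)$. Choose it so that the boundary point $0$ lies on none of the spheres at infinity $\partial P_s$. Let $u(\xi)\in G$ be the translation by $\xi\in\R^{n-1}$, let $e_1$ be the first basis vector of $\R^{n-1}$, and let $a\in G$ be the homothety of ratio $e^{-\Lambda}$.

There are finitely many types of oriented edges. For each type, going from $g$ to $gh$, fix a smooth path $w_h:[0,1]\to G$ such that:
\begin{itemize}
\item $w_h(t)=u(te_1)$ near $t=0$, and $w_h(t)=h\,u((t-1)e_1)$ near $t=1$;
\item the path $t\mapsto w_h(t)\cdot0$ in $\partial\HH^n$ is an immersion;
\item for an $s$-edge, this path avoids $\partial P_s$.
\end{itemize}
To find it, first choose the path in $\partial\HH^n$. Then lift it to $G$, using that the stabilizer of a boundary point is connected. For $n\geq5$ the complement of $\partial P_s$ is connected. For $n=4$ it has two components, and $H_s$ preserves each of them because it acts trivially on $W_s^\perp$.

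By concatenation, a cycle of length $\ell$ gives a smooth closed curve $w:\R/\ell\Z\to\Gamma\backslash G$. We perturb it as follows:
$$
v(t)=w(t)\,u(\xi(t)),\qquad \xi(t)=\delta_0\sum_{i\in\Z}\beta(\nu t-i)\,\xi_i .
$$
Here $\nu$ is a large integer, and $\beta\geq0$ is a smooth function supported in $(-1,1)$ with $\sum_i\beta(t-i)=1$. The vectors $\xi_i$, for $i\in\Z/\nu\ell\Z$, are uniformly distributed in the unit ball of $\R^{n-1}$. They are independent, for all indices and all cycles.

We use the same letters for lifts of these curves to $G$. Since there are finitely many paths $w_h$, we can fix $\nu$ large and then $\delta_0$ small, independently of $\Lambda$, so that the following holds for all values of the $\xi_i$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The function $v^{-1}v'$ and its first three derivatives are bounded by $C$.
\item\label{P2} If $|t-t'|\leq2/\nu$, then $|v(t)^{-1}v(t')\cdot0|\geq|t-t'|/C$.
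\item\label{P3} Over an edge starting at $g$, the element $g^{-1}v(t)$ stays in a fixed compact subset of $G$. For an $s$-edge, $g^{-1}v(t)\cdot0$ stays in a fixed compact subset of $\partial\HH^n\setminus\partial P_s$.
\end{enumerate}

The axes of our tubes will be the closed curves
$$
c(t)=v(t)\,a\cdot o=w(t)\cdot(\xi(t),e^{-\Lambda})
$$
in $N$. Each is freely homotopic to $w(t)\cdot o$, which represents the image of the corresponding cycle in $\Gamma$. So these curves normally generate $\pi_1(N)$.

An {\it arc} is a parameter interval $[i/\nu,(i+1)/\nu]$ of one of the curves. Two arcs are {\it neighbors} if they are equal or consecutive on the same curve. The image $c(\alpha)$ of an arc $\alpha$ depends only on $\xi_i$ and $\xi_{i+1}$. So arcs which are not neighbors have independent images.

\begin{lem}\label{apart}
The $\xi_i$ can be chosen so that $\dist(c(\alpha),c(\alpha'))>2R$ whenever $\alpha$ and $\alpha'$ are not neighbors.
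\end{lem}

\begin{proof}
For $q\in N$, let $p_\alpha(q)$ be the probability that $\dist(q,c(\alpha))\leq2R+1$. We claim that
\begin{equation}\label{prob}
p_\alpha(q)\leq Ce^{-(n-2)\Lambda},\qquad \#\{\alpha:\ p_\alpha(q)>0\}\leq C\Lambda^4 .
\end{equation}

The speed of $c$ is at most $Ce^\Lambda$. So we can fix $Ce^\Lambda$ sample parameters in $\alpha$ whose images are always $1$-dense in $c(\alpha)$. Let $t$ be one of them. By Lemma \ref{cover}\ref{inj}, at most one lift of $q$ lies within $\Lambda+C$ of $w(t)\cdot o$. So $\dist(q,c(t))\leq2R+2$ confines the point $(\xi(t),e^{-\Lambda})$ to one ball of radius $2R+2$ in $\HH^n$. This confines $\xi(t)$ to a Euclidean ball of radius $Ce^{-\Lambda}$. The law of $\xi(t)$ has density at most $C$, since one of the coefficients $\beta(\nu t-i)$ is at least $\frac12$. The probability is therefore at most $Ce^{-(n-1)\Lambda}$. Summing over the sample parameters gives the first bound.

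For the second bound, fix a lift $\tilde q$ of $q$. If $p_\alpha(q)>0$, lift $\alpha$ so that its image can pass within $2R+1$ of $\tilde q$. It lies over an edge of $Y$, whose initial vertex $g$ satisfies $\dist(go,\tilde q)\leq\Lambda+C$. All these vertices $g$ lie in one ball. So the edges belong to at most $C\Lambda^2$ sheets, by Lemma \ref{sparse}.

We check that each sheet contributes at most $C$ edges. This is clear for a bridge. For an $s$-edge, \ref{P3} shows that $g^{-1}c(t)$ lies on a geodesic ray which starts in a fixed compact set and ends in a fixed compact subset of $\partial\HH^n\setminus\partial P_s$. The union of all such rays does not accumulate on $\partial P_s$, so its orthogonal projection to $P_s$ is bounded. Hence $go$ is within a bounded distance of the projection of $\tilde q$ to $gP_s$. This projection depends only on the sheet, so there are at most $C$ possibilities for $g$. Finally, each edge carries $O(\Lambda^2)$ arcs, by Lemma \ref{cycles}. This proves (\ref{prob}).

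For arcs which are not neighbors, let $E_{\alpha\alpha'}$ be the event $\dist(c(\alpha),c(\alpha'))\leq2R$. Condition on the two variables that determine $c(\alpha)$, and apply (\ref{prob}) at the images of the sample parameters of $\alpha$. For every $\alpha$ we obtain
$$
\sum_{\alpha'}\Pr(E_{\alpha\alpha'})\leq Ce^{\Lambda}\cdot\Lambda^4\,e^{-(n-2)\Lambda}=C\Lambda^4e^{-(n-3)\Lambda}.
$$
This tends to $0$, because $n\geq4$.

An event which shares a variable with $E_{\alpha\alpha'}$ involves one of the at most six neighbors of $\alpha$ or $\alpha'$. For large $\Lambda$, the probabilities of all these events add up to at most $\frac14$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with weights $2\Pr(E_{\alpha\alpha'})$, now shows that with positive probability no event occurs.
\end{proof}

\subsection{Construction of the tubes}

Fix the $\xi_i$ as in Lemma \ref{apart}, and consider one of the curves. Write the Lie algebra of $G$ as $\R^{n-1}\oplus\mathfrak p$. The first summand generates the translations $u(\xi)$, and $\mathfrak p$ is the Lie algebra of the stabilizer of $0$. The map $\mathrm{Ad}(a^{-1})$ multiplies the first summand by $e^\Lambda$, and is bounded on $\mathfrak p$.

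Let $\eta(t)\in\R^{n-1}$ be the first component of $v^{-1}v'$. By \ref{P2}, $|\eta|\geq1/C$. Let $SO(n-1)\subset G$ be the group of rotations of the half-space about the vertical axis. Choose a smooth closed curve $\kappa(t)$ in $SO(n-1)$, with its first three derivatives bounded by $C$, such that $\kappa(t)e_1=\eta(t)/|\eta(t)|$. To obtain it, lift $\eta/|\eta|$ horizontally in the bundle $SO(n-1)\to S^{n-2}$, and correct the holonomy over one unit interval inside the connected group $SO(n-2)$.

Put $f(t)=v(t)\kappa(t)a$. Then $f(t)\cdot o=c(t)$, and
$$
f^{-1}f'=e^\Lambda|\eta|\,e_1+O(1).
$$
By \ref{P1}, the first two derivatives of the error term are also bounded. Reparametrize by $dx=\lambda e^\Lambda|\eta|\,dt$, where the constant $\lambda=1+O(e^{-\Lambda})$ is chosen so that the period is an integer $L$. Then
\begin{equation}\label{horo}
f^{-1}\frac{df}{dx}=e_1+O(e^{-\Lambda})\qquad\text{in the $C^2$ norm.}
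\end{equation}

Regard $B(R)$ as a subset of the vertical hyperplane through $o$ orthogonal to $e_1$, and define
$$
\Phi:T_L(R)\to N,\qquad \Phi(x,q)=f(x)\cdot q .
$$
The tensor $\Phi^*g_N$ at $(x,q)$ is a fixed smooth function of $q$ and of $f^{-1}df/dx$. It equals $g_{\rm hyp}$ when $f^{-1}df/dx=e_1$. So (\ref{horo}) gives assertion 1 of Theorem \ref{thick} for large $\Lambda$. In particular, $\Phi$ is an immersion.

We are free to multiply $\kappa$ by a fixed loop generating $\pi_1(SO(n-2))$, supported in one unit interval. Since $n-2\geq2$, this exchanges the two classes of framings of the tube. So we can arrange assertion 2. Assertion 3 has already been checked.

It remains to show that the maps $\Phi$ are injective and have disjoint images. Suppose that two points of the tubes have the same image. The corresponding points of the axes are at distance at most $2R$. By Lemma \ref{apart}, they lie on the same curve, at parameters $t,t'$ with $|t-t'|\leq2/\nu$. Lift this short interval to $G$. The lifts of the two image points are within $2\Lambda+C$ of each other, so they are equal by Lemma \ref{cover}\ref{inj}.

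Consider the geodesic rays from $v(t)\cdot o$ to $v(t)\cdot0$ and from $v(t')\cdot o$ to $v(t')\cdot0$. They start within a bounded distance of each other, and are within $2R$ of each other at time $\Lambda$. So their endpoints satisfy
$$
|v(t)^{-1}v(t')\cdot0|\leq Ce^{-\Lambda}.
$$
By \ref{P2}, $|t-t'|\leq Ce^{-\Lambda}$, and the corresponding values of $x$ differ by at most $C$.

By (\ref{horo}), for any $x_0$ the map $(x,q)\mapsto f(x_0)^{-1}f(x_0+x)\cdot q$ on $[-C,C]\times B(R)$ is within $O(e^{-\Lambda})$, in the $C^1$ norm, of the embedding $(x,q)\mapsto u(xe_1)\cdot q$. For large $\Lambda$ it is therefore injective, and the two points coincide. Theorem \ref{thick} follows.

\end{document}
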